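# The Borel cardinality of Ext and the classification of non-Archimedean abelian orbit equivalence relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the Borel orbit equivalence relations of non-Archimedean abelian Polish groups up to Borel reducibility. Above $E_0$, reducibility is equivalent to an algebraic embedding relation between towers of countable abelian groups. This determines exactly when one extension problem $\mathrm{Ext}(C,A)$ is Borel reducible to another. We deduce that phantom extensions of order one are the only obstruction to reducibility to $E_0^\omega$, that $E_0^\omega$ has continuum many immediate successors in this class, and that every analytic quasi-order is realized by Borel reducibility among the relations $\mathrm{Ext}(C,\mathbb Z)$.

## 1. Introduction

Write $E\le_B E'$ if there is a Borel map $f$ with $xEy\iff f(x)E'f(y)$, and write $\sim_B$ for bireducibility. Let $E_0$ be eventual equality on $2^\omega$, and $E_0^\omega$ its countable power. Let $\mathcal A$ be the class of orbit equivalence relations of Borel actions of non-Archimedean abelian Polish groups.

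The main examples are quotients $G/N$, where $G$ is an abelian Polish group and $N$ is a continuously embedded non-Archimedean Polish group. We identify $G/N$ with its coset relation. For countable abelian groups $C,A$, the group $\mathrm{Ext}(C,A)$ has this form. So do $\lim^1$ groups of towers of countable abelian groups, and integral Čech cohomology and Steenrod homology groups [BLP].

### Previous results

Lupini [L] for torsion $C$, and Casarosa and Lupini [CL] for torsion-free $C$ and $A$, determined the potential Borel class of $\mathrm{Ext}(C,A)$ and showed that it can be arbitrarily high. It is governed by the chain of subgroups $\mathrm{Ph}^\alpha\mathrm{Ext}(C,A)$ of phantom extensions of order $\alpha$. This gives an ordinal-valued necessary condition for reducibility. The rigidity theorems for Ext in [BLP, CL] concern Borel maps that are assumed to be group homomorphisms.

For the class $\mathcal A$, Hjorth and Kechris [HK] showed that nothing lies strictly between $E_0$ and $E_0^\omega$. Ding and Gao [DG] showed that essentially countable members reduce to $E_0$. Allison [A] showed that potentially $\mathbf\Pi^0_3$ members reduce to $E_0^\omega$, and that each potential class has a universal member. See also [S1, AS]. Above $E_0^\omega$, to my knowledge, Borel members of $\mathcal A$ had been separated only by potential class, and no criterion for reducibility was known.

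### The invariant

Let $N$ be a non-Archimedean abelian Polish group. Fix a base $N=V_0\supseteq V_1\supseteq\cdots$ of open subgroups. Call a Polish $N$-space $X$ *tight* if, for every $k$,
$$x\sim_k y\iff y\in\overline{V_kx}$$
defines a closed equivalence relation. Coset actions are tight, and every Borel action has a tight topology (Lemma 2.1). With $N_x$ the stabilizer of $x$, put
$$S_k(x)=\{n\in N: nx\sim_k x\},\qquad D_k(x)=S_k(x)/(V_k+N_x).$$
The inclusions $S_{k+1}(x)\subseteq S_k(x)$ make $\mathbf D(x)=(D_k(x))_k$ a tower of countable abelian groups. It is *reduced*, meaning that $\lim\mathbf D(x)=0$.

Call a morphism of reduced towers an *embedding* if it induces an injection on $\lim^1$. Equivalently, its kernel is pro-zero and its cokernel is reduced.

### New results

**Theorem A (classification).** *Let $X,X'$ be tight spaces for non-Archimedean abelian Polish groups $N,N'$, with Borel orbit equivalence relations $E,E'$. Suppose $E'\not\le_BE_0$. Then $E\le_BE'$ if and only if there are a Borel map $h:X\to X'$ and a Borel family of embeddings $\phi_x:\mathbf D(x)\to\mathbf D(h(x))$.*

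The excluded case is classical: $E'$ is then smooth or bireducible with $E_0$.

For $G/N$, the tower is $D_k=(N\cap\overline{V_k})/V_k$ at every point, with closures taken in $G$. Hence, unless $G'/N'\le_BE_0$,
$$G/N\le_BG'/N'\iff\text{the tower of }G/N\text{ embeds in the tower of }G'/N'.$$

Following [CL], call $C$ *coreduced* if $\mathrm{Hom}(C,\mathbb Z)=0$. For torsion-free $C$, let $\sigma C$ be the sum of its coreduced subgroups of finite rank, and let $\partial C=C/\sigma C$. Every countable torsion-free group is the direct sum of a free group and a coreduced group, and the free summand does not affect Ext.

**Theorem B (extension problems).** *All groups in this statement are countable, torsion-free and abelian.*

1. *If $C_0\subseteq C_1\subseteq\cdots$ are pure finite-rank subgroups with union $C$, then the tower of $\mathrm{Ext}(C,A)$ is isomorphic to $\big(\mathrm{Hom}(C_k,A)/\mathrm{Hom}(C,A)|_{C_k}\big)_k$.*
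2. *Let $C,C'$ be coreduced, with $\mathrm{Ext}(C',\mathbb Z)\not\le_BE_0$ (this is automatic if $\partial C'\ne0$). Then $\mathrm{Ext}(C,\mathbb Z)\le_B\mathrm{Ext}(C',\mathbb Z)$ if and only if there is a surjective homomorphism $\partial C'\to\partial C$ with coreduced kernel.*
3. *Every coreduced $B$ is isomorphic to $\partial C_B$ for some coreduced $C_B$.*

**Theorem C (dichotomy).** *There is a countable torsion-free abelian group $C_*$ such that every $E\in\mathcal A$, Borel or not, satisfies exactly one of the following.*

1. *$E\le_BE_0^\omega$.*
2. *$\mathrm{Ext}(C_*,A)\le_BE$ for some countable torsion-free $A$ with $\mathrm{Ph}^1\mathrm{Ext}(C_*,A)\neq0$.*

Write $E_B=\mathrm{Ext}(C_B,\mathbb Z)$.

**Theorem D (the degrees).**

1. *For nonzero coreduced torsion-free $B,B'$ of finite rank, $E_B\sim_BE_{B'}$ if and only if $B\cong B'$.*
2. *For noncyclic $B\subseteq\mathbb Q$ we have $E_0^\omega<_BE_B$, and every $E\in\mathcal A$ with $E<_BE_B$ reduces to $E_0^\omega$.*
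3. *For every analytic quasi-order $\preceq$ on a Polish space there is a Borel assignment $z\mapsto C_z$ of countable torsion-free abelian groups such that*
$$z\preceq w\iff\mathrm{Ext}(C_z,\mathbb Z)\le_B\mathrm{Ext}(C_w,\mathbb Z).$$

By (2), no countable list of relations from $\mathcal A$ can replace the second alternative of Theorem C. By [CL, §§11, 13], the relations in (1) all have the same potential class, so potential class is far from a complete invariant. The proof of (3) also shows that epimorphism between countable abelian groups is a complete analytic quasi-order, which answers [GLNP, Question 1.2].

Theorem A has two halves. Section 3 shows that every Borel homomorphism between these equivalence relations generically induces a morphism of towers. Sections 4 and 5 build a reduction on the whole space from embeddings of towers.

The tower $\mathbf D$ generalizes the first derived tower of [CL] and is related to Solecki's group trees [S1]. The use of the Gao–Jackson theorem follows [DG, A]. Lemma 4.3 is a Glimm–Effros construction in the style of [HK].

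## 2. Preliminaries

Besides standard descriptive set theory [K], we use these results.

* **(T1)** Every Borel action of a Polish group $N$ is continuous for some compatible Polish topology. If the orbit relation is Borel, then $\{(x,y):y\in Ox\}$ is Borel for every open $O\subseteq N$ [BK, 5.2.1 and 7.1.2].
* **(T2)** Orbit relations of Borel actions of countable abelian groups are hyperfinite [GJ]. Hyperfinite relations reduce to $E_0$ [DJK].
* **(T3)** If $E\le_BE_0^\omega$, then $E\le_BE_0$ or $E\sim_BE_0^\omega$ [HK].
* **(T4)** A tower of countable abelian groups has $\lim^1=0$ if and only if it is Mittag-Leffler [G]. So a reduced one has $\lim^1=0$ if and only if it is *pro-zero*: for each $k$, some bonding map $D_l\to D_k$ is zero.

### Towers

Bonding maps are denoted by $\beta$, and
$$\lim{}^1\mathbf D=\prod_kD_k\Big/\big\{(u_k-\beta u_{k+1})_k\big\}.$$
Passing to a subsequence $k_0<k_1<\cdots$ gives an isomorphic tower. On $\lim^1$ this isomorphism is induced by
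$$(d_k)_k\mapsto\Big(\sum_{k_j\le k<k_{j+1}}d_k\Big)_j,$$
with each summand mapped into $D_{k_j}$. A morphism $\phi:\mathbf D\to\mathbf D'$ is represented by such a subsequence and homomorphisms $\phi_j:D_{k_j}\to D'_j$ commuting with the bonding maps. It induces a map $\phi_*$ on $\lim^1$.

Suppose $\mathbf D,\mathbf D'$ are reduced, and let $\mathbf K,\mathbf I,\mathbf Q$ be the levelwise kernel, image and cokernel of $\phi$. There are exact sequences
$$0\to\lim{}^1\mathbf K\to\lim{}^1\mathbf D\to\lim{}^1\mathbf I\to0,\qquad 0\to\lim\mathbf Q\to\lim{}^1\mathbf I\to\lim{}^1\mathbf D'.$$
Together with (T4), they show that our two descriptions of embeddings agree.

### Tight actions

**Lemma 2.1.** *Every standard Borel $N$-space has a compatible tight Polish topology.*

*Proof.* Let $\mathcal T_0$ be given by (T1). Given $\mathcal T_i$ with a countable base $\mathcal U_i$, form $\mathcal T_{i+1}$ by declaring open the closed sets $n(X\setminus V_kU)$, for $n\in N$, $k\in\omega$, $U\in\mathcal U_i$. There are countably many such sets, they are permuted by $N$, and each is invariant under an open subgroup. So $\mathcal T_{i+1}$ is Polish and the action remains continuous. The same holds for the topology generated by all the $\mathcal T_i$ [K, 13.2, 13.3].

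This last topology has base $\mathcal U=\bigcup_i\mathcal U_i$, and every $V_kU$ with $U\in\mathcal U$ is clopen. Hence $y\in\overline{V_kx}$ if and only if $x$ and $y$ belong to the same sets $V_kU$. This is a closed equivalence relation. ∎

From now on $X$ is tight, with orbit relation $E$. Fix a countable dense subgroup $\Gamma=\{\gamma_0,\gamma_1,\dots\}$ of $N$. Primes denote the corresponding objects for $X'$.

Since $N$ is abelian, it preserves each $\sim_k$, and $S_k(x)$ is the setwise stabilizer of $\overline{V_kx}$. The $\sim_0$-classes $\overline{Nx}$ are called *components*. Every $\Gamma$-orbit is dense in its component. We write $[s]_k$ for the class of $s\in S_k(x)$ in $D_k(x)$, and regard it as a subset of $N$.

We will use the following observation.

$(*)$ *If $n_{k+1}-n_k\in V_k+N_x$ for all $k$, then some $n\in N$ satisfies $n-n_k\in V_k+N_x$ for all $k$.*

Indeed, change the $n_k$ recursively by elements of $N_x$ so that $n_{k+1}-n_k\in V_k$, and take the limit.

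**Lemma 2.2.**

(a) *If $x_k\sim_ky$ for all $k$, then $x_k\to y$. In particular $N_x=\bigcap_kS_k(x)$.*

(b) *$S_k(x)$, $N_x$ and $\mathbf D(x)$ depend only on the component of $x$.*

(c) *For $d\in D_k(x)$, the set $(\Gamma\cap d)x$ is dense in $\overline{V_kx}$.*

(d) *$\mathbf D(x)$ is reduced.*

*Proof.* Part (a) follows from continuity of the action. For (b), the set $\{x:nx\sim_kx\}$ is closed and $N$-invariant, so it is a union of components. For (c), if $s\in d$, then $\Gamma\cap(s+V_k)$ is dense in $s+V_k$, and $\overline{V_ksx}=\overline{V_kx}$. For (d), let $([s_k]_k)_k\in\lim\mathbf D(x)$. By $(*)$, one element $s$ represents all the $[s_k]_k$. Then $s\in\bigcap_kS_k(x)=N_x$. ∎

Define
$$xR_ky\iff\exists n\in N\ (nx\sim_ky),\qquad R=\bigcap_kR_k.$$
The witness $n$ can always be taken in $\Gamma$. If $xRy$, then $x$ and $y$ lie in one component. Choose a *connecting sequence*, that is, elements $n_k$ with $n_kx\sim_ky$. Then $n_{k+1}-n_k\in S_k(x)$, and we define
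$$\delta(x,y)=\text{the class of }([n_{k+1}-n_k]_k)_k\text{ in }\lim{}^1\mathbf D(x).$$
The other connecting sequences are exactly the sequences $(n_k+s_k)$ with $s_k\in S_k(x)$, so $\delta$ is well defined. Both $R$ and $\delta$ can be computed along any subsequence of $(V_k)$.

**Lemma 2.3.** *$xEy$ if and only if $xRy$ and $\delta(x,y)=0$.*

*Proof.* If $y=nx$, use the constant connecting sequence. Conversely, if $\delta(x,y)=0$, there is a connecting sequence with $[n_{k+1}-n_k]_k=0$ for all $k$. By $(*)$, some $n$ has $nx\sim_ky$ for all $k$. Thus $nx=y$. ∎

For $G/N$, the $R$-class of $0$ is $\bigcap_k(N+\overline{V_k})$. Its quotient by $N$ is the first Solecki subgroup $s_1(G/N)$ [S2]. The homomorphism $y\mapsto\delta(0,y)$ identifies $s_1(G/N)$ with $\lim^1\mathbf D$; surjectivity is proved in Step 5 below. For countable torsion-free $C,A$, we have $s_1\mathrm{Ext}(C,A)=\mathrm{Ph}^1\mathrm{Ext}(C,A)$ by [CL].

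Finally, a family of morphisms $\phi_x:\mathbf D(x)\to\mathbf D(h(x))$ is *Borel* if it has representatives $(k_j(x),\phi_{x,j})_j$ such that the functions $k_j$ and the sets
$$\{x:\gamma\in S_{k_j(x)}(x)\text{ and }\gamma'\in\phi_{x,j}[\gamma]_{k_j(x)}\}\qquad(\gamma\in\Gamma,\ \gamma'\in\Gamma')$$
are Borel.

## 3. Rigidity

In this section $E$ and $E'$ need not be Borel.

**Theorem 3.1.** *Let $Y$ be a component of $X$ with tower $\mathbf D$. Let $f:Y\to X'$ be Borel, with $xEy\Rightarrow f(x)E'f(y)$. Then $f$ maps some dense $G_\delta$ set $Z\subseteq Y$ into one component, with tower $\mathbf D'$ say, and there is a morphism $\phi:\mathbf D\to\mathbf D'$ such that*
$$f(x)\,R'f(y)\quad\text{and}\quad\delta(f(x),f(y))=\phi_*\delta(x,y)\tag{1}$$
*whenever $x,y\in Z$ and $xRy$. If $f$ is a reduction, then $\phi$ is an embedding.*

For example, if $N$ is dense in $G$, every Borel map $G/N\to G'/N'$ is generically affine on the cosets of $s_1(G/N)$, with the same linear part on all of them.

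*Proof.* **Step 1: a continuous cocycle.** The map $x\mapsto\overline{N'f(x)}$ into the Effros Borel space is Borel and $N$-invariant. By the topological zero-one law, it has a constant value $Y'$ on an invariant comeager Borel set $Y_0$.

Divide $N$ and $N'$ by the common stabilizers of the points of $Y$ and of $Y'$, respectively, and replace $V_k,V'_j,\Gamma$ by their images. This does not change $\sim_k$, the towers, or $\delta$. So we may assume that both actions are free.

Define $c:N\times Y_0\to N'$ by $f(nx)=c(n,x)f(x)$. It has Borel graph, so it is Borel. It satisfies $c(m+n,x)=c(m,nx)+c(n,x)$. Commutativity gives
$$c(m,nx)-c(m,x)=c(n,mx)-c(n,x).\tag{2}$$

Choose a comeager set $\Omega\subseteq N\times Y_0$ such that $c|_\Omega$ is continuous. By the Kuratowski–Ulam theorem there is a $\Gamma$-invariant dense $G_\delta$ set $Z\subseteq Y_0$ such that $f|_Z$ is continuous and $\{m:(m,x)\in\Omega\}$ is comeager for each $x\in Z$.

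Then $c$ is continuous on $\Gamma\times Z$, where $\Gamma$ has the topology inherited from $N$. Indeed, suppose $(g_i,x_i)\to(g,x)$ in $\Gamma\times Z$. Choose $m\in N$ so that all the points $(m+g_i,x_i)$, $(m,g_ix_i)$, $(m+g,x)$, $(m,gx)$ lie in $\Omega$. Then
$$c(g_i,x_i)=c(m+g_i,x_i)-c(m,g_ix_i)\to c(g,x).$$

**Step 2: independence of the base point.** Put
$$P_{j,k}=\{x\in Z:c(v,x)\in V'_j\text{ for all }v\in\Gamma\cap V_k\},$$
and let $O_{j,k}$ be its interior in $Z$. These sets increase with $k$ and decrease with $j$. Continuity at $(0,x)$ gives $Z=\bigcup_kO_{j,k}$ for every $j$. The set $P_{j,k}$ is closed in $Z$ and invariant under $\Gamma\cap V_k$. Hence it is invariant under the group $\Gamma\cap S_k$, and so is $O_{j,k}$.

*Claim. For $s\in\Gamma\cap S_k$ and $x\in O_{j,k}$ we have $c(s,x)\in S'_j$, and $[c(s,x)]_j$ does not depend on $x\in O_{j,k}$.*

Choose $v_i\in\Gamma\cap V_k$ with $v_ix\to sx$. Then
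$$f(sx)=\lim_ic(v_i,x)f(x)\in\overline{V'_jf(x)},$$
so $c(s,x)\in S'_j$. If $\gamma\in\Gamma$ and $\gamma x\in O_{j,k}$, two applications of (2) give
$$\begin{aligned}c(s,\gamma x)-c(s,x)&=c(\gamma,sx)-c(\gamma,x)\\&=\lim_i\big(c(\gamma,v_ix)-c(\gamma,x)\big)\\&=\lim_i\big(c(v_i,\gamma x)-c(v_i,x)\big)\in V'_j.\end{aligned}$$
Since $\Gamma x$ is dense and $c(s,\cdot)$ is continuous on $Z$, the claim follows.

**Step 3: the morphism.** Suppose $O_{j,k}\neq\emptyset$. By the claim, the invariance of $O_{j,k}$, and the cocycle identity, $s\mapsto[c(s,x)]_j$ is additive on $\Gamma\cap S_k$ for $x\in O_{j,k}$. It vanishes on $\Gamma\cap V_k$. So it defines a homomorphism $\phi_{j,k}:D_k\to D'_j$.

These homomorphisms commute with the bonding maps in both indices, because $O_{j+1,k}\subseteq O_{j,k}\subseteq O_{j,k+1}$. Set $k_{-1}=-1$, and let $k_j$ be the least $k>k_{j-1}$ with $O_{j,k}\ne\emptyset$. The maps $\phi_j=\phi_{j,k_j}$ define $\phi$.

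**Step 4: proof of (1).** Let $x,y\in Z$ have a connecting sequence $(n_l)$ in $\Gamma$. Then $n_lx\to y$ in $Z$. So we can choose a strictly increasing sequence $l_j\ge k_j$ such that $n_lx\in O_{j,l_j}$ for all $l\ge l_j$. Put $m_j=c(n_{l_j},x)$. For $l\ge l_j$ we have $n_l-n_{l_j}\in\Gamma\cap S_{l_j}$, and therefore
$$c(n_l,x)-m_j=c(n_l-n_{l_j},\,n_{l_j}x)\in\phi_j[n_l-n_{l_j}]_{k_j}\subseteq S'_j.\tag{3}$$
Thus $f(n_lx)\sim_jm_jf(x)$. Letting $l\to\infty$ gives $f(y)\sim_jm_jf(x)$. So $(m_j)$ connects $f(x)$ to $f(y)$. By (3),
$$[m_{j+1}-m_j]_j=\phi_j[n_{l_{j+1}}-n_{l_j}]_{k_j}.$$
Since $(n_{l_j})_j$ connects $x$ to $y$ along the subsequence $(V_{k_j})$, this proves (1).

**Step 5: injectivity.** Let $(d_k)\in\prod_kD_k$ and $x\in Z$. By Lemma 2.2(c), we can recursively choose $s_k\in\Gamma\cap d_k$ so that the points $x_k=(s_0+\dots+s_{k-1})x$ form a Cauchy sequence for a complete metric on $Z$. Let $y\in Z$ be the limit. Since $x_l\sim_kx_k$ for $l\ge k$, we have $y\sim_kx_k$. So $xRy$, and $\delta(x,y)$ is the class of $(d_k)$.

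If $\phi_*$ kills this class, then $f(x)E'f(y)$ by (1) and Lemma 2.3. If $f$ is a reduction, it follows that $xEy$, so the class is zero. ∎

## 4. Two constructions

A *cocycle* on an equivalence relation is a map $\alpha$ from the relation to an abelian group such that $\alpha(x,z)=\alpha(x,y)+\alpha(y,z)$.

**Lemma 4.1.** *Fix $k$.*

(a) *There is a Borel reduction $e_k:X\to2^\omega$ of $R_k$ to $E_0$.*

(b) *There are Borel maps $\tau_m=\tau^k_m:X\to X$ such that $\tau_0=\mathrm{id}$, $\tau_mx\,R_k\,x$, and $xR_ky$ implies $\tau_mx=\tau_my$ for all large $m$.*

(c) *Every cocycle $\alpha$ on $R_k$ satisfies $\alpha(x,y)=\sum_m(b_m(y)-b_m(x))$, where $b_m(x)=\alpha(\tau_{m+1}x,\tau_mx)$. Almost all terms of the sum vanish.*

(d) *There is a Borel cocycle $n_k:R_k\to\Gamma$ with $n_k(x,y)x\sim_ky$.*

*Proof.* The Borel map $x\mapsto\overline{V_kx}$ reduces $R_k$ to the orbit relation of $\Gamma$ on the Effros Borel space of $X$. By (T2), that relation is an increasing union of finite Borel equivalence relations $F_m$. This gives (a).

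For $m\ge1$, take the least member of the $F_m$-class of $\overline{V_kx}$ in a fixed Borel linear order. Let $\tau_mx$ be the point chosen from this closed set by a fixed Borel selector. This gives (b). Part (c) follows by telescoping.

For (d), let $a_m(x)$ be the first $\gamma\in\Gamma$ with $\gamma\,\tau_{m+1}x\sim_k\tau_mx$. Then $n_k(x,y)=\sum_m(a_m(y)-a_m(x))$ is a Borel cocycle. It has the required property because $\big(\sum_{m<M}a_m(x)\big)\tau_Mx\sim_kx$ for all $M$, and likewise for $y$. ∎

**Corollary 4.2.** *$E\le_BE_0^\omega$ if and only if every $\mathbf D(x)$ is pro-zero.*

*Proof.* If every $\mathbf D(x)$ is pro-zero, then $E=R$ by Lemma 2.3, and $(e_k)_k$ reduces $R$ to $E_0^\omega$. Conversely, $E_0^\omega$ is the coset relation of $((\mathbb Z/2)^{(\omega)})^\omega$ in $((\mathbb Z/2)^\omega)^\omega$, whose tower is zero. Apply Theorem 3.1 and (T4). ∎

The next lemma realizes prescribed values of $\delta$.

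**Lemma 4.3.** *Let $z\in X$, and suppose that no bonding map $D_{r+1}(z)\to D_r(z)$ is surjective. Let $I=\bigsqcup_rI_r$ be countably infinite, and let $\lambda(i)\in D_r(z)$ be given for each $i\in I_r$. Then there is a continuous map $\theta:2^I\to\overline{Nz}$ such that $\theta(u)R\,\theta(v)$ if and only if $u$ and $v$ differ in only finitely many places on each $I_r$. In that case $\delta(\theta(u),\theta(v))$ is the class of*
$$\Big(\sum_{i\in I_r}(v_i-u_i)\lambda(i)\Big)_r.$$

*Proof.* First, for every $n\in N$, the closed set $\{x\in\overline{V_rz}:x\sim_{r+1}nz\}$ is nowhere dense in $\overline{V_rz}$. Otherwise, by Lemma 2.2(c), every $d\in D_r$ would meet $n+S_{r+1}$. Applying this to $d$ and to $0$ and subtracting, every $d$ would meet $S_{r+1}$. This contradicts the hypothesis.

Identify $I$ with $\omega$, and fix a complete metric $\rho$ on $X$. We recursively choose $g_m\in\Gamma$ and $\varepsilon_m>0$, starting from $\varepsilon_0=1$. For $a\in2^m$ write $g(a)=\sum_{i<m}a_ig_i$.

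If $m\in I_r$, let $g_m$ be the first element of $\Gamma\cap\lambda(m)$ such that

* $\rho\big((g(a)+g_m)z,\ g(a)z\big)<\varepsilon_m$ for all $a\in2^m$;
* $g_m\notin\pm\gamma_i+g(a)-g(b)+S_{r+1}$ for all $i\le m$ and $a,b\in2^m$.

The first condition holds whenever $g_mz$ is close enough to $z$. The second asks that $g_mz$ avoid finitely many nowhere dense subsets of $\overline{V_rz}$. So $g_m$ exists by Lemma 2.2(c).

By the second condition, if $a,b\in2^{m+1}$ and $a_m\neq b_m$, then $(g(a)z,g(b)z)$ lies outside the closed set
$$Q_m=\{(x,y):\gamma_ix\sim_{r+1}y\text{ for some }i\le m\}.$$
Let $\varepsilon_{m+1}$ be one third of the minimum of $\varepsilon_m$ and the distances of these finitely many pairs from $Q_m$, in the maximum metric.

Define $\theta(u)=\lim_mg(u|m)z$. We have $\rho(\theta(u),g(u|m)z)\le\frac32\varepsilon_m$. So $\theta$ is continuous, and $(\theta(u),\theta(v))\notin Q_m$ whenever $u_m\ne v_m$. In particular, if $u$ and $v$ differ infinitely often on $I_r$, then $\theta(u)R_{r+1}\theta(v)$ fails.

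Suppose instead that they differ finitely often on every $I_r$. Put
$$s_r=\sum_{i\in I_r}(v_i-u_i)g_i\in S_r,\qquad t_r=s_0+\dots+s_{r-1}.$$
Let $v^m$ agree with $v$ below $m$ and with $u$ elsewhere. By continuity of the action,
$$\theta(v^m)=\big(g(v|m)-g(u|m)\big)\theta(u).$$
For fixed $r$ and large $m$, this point lies in $(t_r+S_r)\theta(u)$, so it is $\sim_r$-equivalent to $t_r\theta(u)$. Letting $m\to\infty$ gives $\theta(v)\sim_rt_r\theta(u)$. Thus $(t_r)$ is a connecting sequence, and $\delta(\theta(u),\theta(v))$ is the class of $([s_r]_r)_r$. ∎

## 5. Proof of Theorem A

By (T1), the conditions $\gamma\in V_k+N_x$ and $\gamma\in S_k(x)$ are Borel in $x$, and likewise in $X'$. So the towers depend on the point in a Borel way.

**Necessity.** Let $f$ be a Borel reduction. Theorem 3.1 supplies a target component $Y'$ and an embedding $\phi$ for each component $\overline{Nx}$. We check that they are Borel in $x$.

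If $W\subseteq X\times X$ is Borel and $U$ is open, then
$$\{x:W_x\cap U\cap\overline{Nx}\text{ is nonmeager in }\overline{Nx}\}$$
is Borel, by the usual induction on $W$ [K, proof of 16.1]. So the quantifier "for nonmeager many $y\in\overline{Nx}$" preserves Borelness.

The component $Y'$ meets an open set $U'$ if and only if $f(y)\in N'U'$ for nonmeager many $y\in\overline{Nx}$. We can therefore choose $h(x)\in Y'$ in a Borel way.

Next, by (T1), the set
$$\tilde P_{j,k}=\{y:f(\gamma y)\in V'_jf(y)\text{ for all }\gamma\in\Gamma\cap(V_k+N_y)\}$$
is Borel. Its trace on $Z$ is the relatively closed set $P_{j,k}$. Hence $O_{j,k}\ne\emptyset$ if and only if $\tilde P_{j,k}$ is nonmeager in $\overline{Nx}$, so the functions $k_j(x)$ are Borel.

Finally, for $\gamma\in\Gamma\cap S_k(x)$, we have $\gamma'\in\phi_{j,k}[\gamma]_k$ if and only if nonmeager many $y\in\overline{Nx}$ satisfy both $y\in\tilde P_{j,k}$ and $f(\gamma y)\in(\gamma'+V'_j)f(y)$. So the family is Borel.

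**Sufficiency.** Let $h$ and $(\phi_x)$ be given. By (T4), if $\mathbf D(h(x))$ is pro-zero, then so is $\mathbf D(x)$. If all towers of $X'$ are pro-zero, then $E\le_BE_0^\omega\sim_BE'$ by Corollary 4.2 and (T3).

Otherwise fix $z_0\in X'$ whose tower is not pro-zero. On the Borel set where $\mathbf D(x)$ is pro-zero, redefine $h(x)=z_0$ and $\phi_x=0$. Now no $\mathbf D(h(x))$ is pro-zero.

Let $x\mapsto x^*$ select one point from each component in a Borel way, on $X$ and on $X'$. Replace $h(x)$ by $h(x^*)^*$, and $\phi_x$ by $\phi_{x^*}$. Then $h$ and the representatives of $\phi$ are constant on components, and distinct values of $h$ lie in distinct components.

*The target.* Suppose $\mathbf D(z)$ is not pro-zero. Only finitely many $j$ have the property that all the maps $D_l(z)\to D_j(z)$ are onto. Otherwise these $j$ would index a reduced tower with surjective bonding maps, which must be zero. So we can choose $j_0(z)<j_1(z)<\cdots$, Borel in $z$, such that no map $D_{j_{r+1}}(z)\to D_{j_r}(z)$ is onto.

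Put $I_r=\{r\}\times\omega\times(\Gamma'\sqcup\{*\})$. Let $\lambda_z(r,m,\gamma')=[\gamma']_{j_r(z)}$ if $\gamma'\in S_{j_r(z)}(z)$, and let all other labels be zero. Lemma 4.3, applied along $(V'_{j_r(z)})_r$, gives a map $\theta_z$. Its construction uses only first choices from $\Gamma'$ and distances to countably many fixed closed sets. Hence $(z,u)\mapsto\theta_z(u)$ is Borel.

*The source.* Restricting $\phi_x$ to these indices gives homomorphisms
$$\psi_{x,r}:D_{l_r(x)}(x)\to D_{j_r(h(x))}(h(x)),$$
where $l_0(x)<l_1(x)<\cdots$ are Borel and constant on components. With the cocycles $n_k$ of Lemma 4.1, put
$$\alpha_r=n_{l_{r+1}}-n_{l_r}.$$
On each component this is a cocycle on $R_{l_{r+1}}$ with values in $\Gamma\cap S_{l_r}$. By Lemma 4.1(c), there are Borel functions $b_{r,m}(x)\in\Gamma\cap S_{l_r}(x)$ such that, whenever $xRy$,
$$\alpha_r(x,y)=\sum_m\big(b_{r,m}(y)-b_{r,m}(x)\big),$$
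with almost all terms zero. By definition, $([\alpha_r(x,y)]_{l_r})_r$ represents $\delta(x,y)$.

Define $u_x\in2^I$ by the following rules.

* $u_x(r,m,*)=e_r(x)(m)$.
* $u_x(r,m,\gamma')=1$ if and only if $\gamma'$ is the first element of $\Gamma'$ in the coset $\psi_{x,r}[b_{r,m}(x)]_{l_r}$.

Set $f(x)=\theta_{h(x)}(u_x)$. This map is Borel.

*Verification.* Suppose $xRy$. Then $h(x)=h(y)$, and $u_x,u_y$ differ finitely often on each $I_r$. Moreover,
$$\sum_{i\in I_r}(u_y(i)-u_x(i))\lambda_{h(x)}(i)=\psi_{x,r}[\alpha_r(x,y)]_{l_r}.$$
By Lemma 4.3, $f(x)R'f(y)$ and $\delta(f(x),f(y))=(\phi_x)_*\delta(x,y)$.

Conversely, suppose $f(x)R'f(y)$. Then $h(x)$ and $h(y)$ lie in one component, so they are equal. Lemma 4.3 now gives $e_r(x)E_0e_r(y)$ for all $r$, that is, $xRy$.

Since $(\phi_x)_*$ is injective, Lemma 2.3 yields $xEy\iff f(x)E'f(y)$. ∎

## 6. Proof of Theorem B

**Part (1).** Let $q:F=\mathbb Z^{(C)}\to C$ be the canonical surjection, with kernel $K$. Then $\mathrm{Hom}(K,A)$ is the Polish group of symmetric cocycles. The relation $\mathrm{Ext}(C,A)$ is the orbit relation of $N=\mathrm{Hom}(F,A)$, acting by adding restrictions. Every stabilizer equals $\mathrm{Hom}(C,A)$.

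Let $F_k$ be spanned by the first $k$ basis elements, and let $V_k=\{n:n|_{F_k}=0\}$. Then $n\in S_k$ if and only if, for every $m\ge k$, some $v\in V_k$ agrees with $n$ on $K\cap F_m$. Since $F_m$ is a summand of $F$, this says that for every $m\geq k$ there is $\psi\in\mathrm{Hom}(qF_m,A)$ with $n|_{F_k}=\psi q|_{F_k}$. So $S_k/V_k$ is the group of homomorphisms $qF_k\to A$ that extend to every $qF_m$. Up to here, torsion-freeness has not been used.

Let $C_k$ be the pure hull of $qF_k$. Then $qF_m\cap C_k$ is a summand of $qF_m$. Extensions from $qF_k$ to subgroups of $C_k$ are unique, because $A$ is torsion-free. Hence $S_k/V_k=\mathrm{Hom}(C_k,A)$, which gives the formula. Any two exhaustions by pure finite-rank subgroups interleave, so they give isomorphic towers. ∎

For a tower $\mathbf D$ of finitely generated free groups, put $\mathbf D^\vee=\operatorname{colim}_k\mathrm{Hom}(D_k,\mathbb Z)$. This is the standard duality between such towers and countable torsion-free groups, also used in [CL]. Morphisms $\mathbf D\to\mathbf D'$ correspond to homomorphisms $\mathbf D'^\vee\to\mathbf D^\vee$. There are natural isomorphisms
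$$\lim\mathbf D=\mathrm{Hom}(\mathbf D^\vee,\mathbb Z),\qquad\lim{}^1\mathbf D=\mathrm{Ext}(\mathbf D^\vee,\mathbb Z).$$

**Lemma 6.1.** *Under this duality, embeddings of reduced towers correspond to surjections with coreduced kernel.*

*Proof.* Let $u:B'\to B$ be a homomorphism of countable coreduced groups, with image $J$. Then $u^*$ factors as
$$\mathrm{Ext}(B,\mathbb Z)\twoheadrightarrow\mathrm{Ext}(J,\mathbb Z)\to\mathrm{Ext}(B',\mathbb Z).$$
Since $J$ and $B'$ are coreduced, the kernels of these two maps are $\mathrm{Ext}(B/J,\mathbb Z)$ and $\mathrm{Hom}(\ker u,\mathbb Z)$. By Stein's theorem, a countable abelian group $Q$ with $\mathrm{Ext}(Q,\mathbb Z)=0$ is free. Since $B$ is coreduced, the first kernel therefore vanishes exactly when $J=B$. ∎

**Part (2).** Splitting off copies of $\mathbb Z$, write $C_k$ as the direct sum of a coreduced group $\Sigma_k$ and a finitely generated free group. Then $\Sigma_k$ is the largest coreduced subgroup of $C_k$, so $\sigma C=\bigcup_k\Sigma_k$. By part (1), the tower of $\mathrm{Ext}(C,\mathbb Z)$ is $(\mathrm{Hom}(C_k/\Sigma_k,\mathbb Z))_k$. Its dual is $\operatorname{colim}_kC_k/\Sigma_k=\partial C$. Apply Theorem A and Lemma 6.1. The parenthetical assertion follows from Corollary 4.2. ∎

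**Part (3).** Let $q:F=\mathbb Z^{(B)}\to B$ be the canonical surjection, with kernel $K$. Inside $\mathbb QF\oplus\bigoplus_{k\in K}\mathbb Qa_k$, put
$$\Sigma=\sum_{k\in K}\big(\mathbb Z[\tfrac12]\,a_k+\mathbb Z[\tfrac13]\,(k-a_k)\big),\qquad C_B=F+\Sigma.$$
Extend $q$ linearly by $q(a_k)=0$. Since $K\subseteq\Sigma$, this maps $C_B$ onto $B$ with kernel $\Sigma$. Clearly $\Sigma\subseteq\sigma C_B$. Also $C_B$ is coreduced, because $\Sigma$ and $B$ are.

Let $H\subseteq C_B$ have finite rank. Then $H\subseteq\mathbb QF'\oplus\bigoplus_{k\in K'}\mathbb Qa_k$ for a finite set $K'$ and a finitely generated summand $F'$ of $F$ containing $K'$. Write an element of $H$ as
$$x+\sum_k\big(s_ka_k+t_k(k-a_k)\big),\qquad x\in F,\ s_k\in\mathbb Z[\tfrac12],\ t_k\in\mathbb Z[\tfrac13].$$
For $k\notin K'$ we must have $s_k=t_k\in\mathbb Z$, so those terms can be absorbed into $x$. After this, $x\in F\cap\mathbb QF'=F'$. Thus $q(H)\subseteq q(F')$ is free, and it is zero if $H$ is coreduced. Hence $\sigma C_B=\Sigma$ and $\partial C_B\cong B$. ∎

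## 7. Proofs of Theorems C and D

We use the classical device of marking subgroups by divisibility. Let $L$ be a countable free abelian group, with a direct summand $L_p$ for each prime $p$. Unspecified summands are zero. Put
$$A=L+\sum_p\mathbb Z[1/p]\,L_p\subseteq\mathbb QL.\tag{4}$$
The group $A$ is the intersection of its localizations $A_{(p)}=\mathbb Z_{(p)}L+\mathbb QL_p$. Consequently,
$$\bigcap_mp^mA=A\cap\mathbb QL_p.\tag{5}$$

**Proposition 7.1.** *There is a countable torsion-free $C_*$ such that every reduced tower of countable abelian groups is isomorphic to the tower of $\mathrm{Ext}(C_*,A)$ for some countable torsion-free $A$.*

*Proof.* Fix distinct primes $p_k,q_k$. For a tower $\mathbf P$ of countable free abelian groups, define $A(\mathbf P)$ by (4), with
$$L=\bigoplus_kP_k,\qquad L_{p_k}=P_k,\qquad L_{q_k}=\{x-\beta x:x\in P_{k+1}\}.$$
Let $C_*$ be the group obtained from the tower $P_k=\mathbb Ze_k$ with $\beta e_{k+1}=e_k$. Let $C_k$ be the pure hull of $e_0,\dots,e_k$. Comparing localizations shows that $C_k$ is generated by the groups $\mathbb Z[1/p_i]e_i$ for $i\le k$ and $\mathbb Z[1/q_i](e_{i+1}-e_i)$ for $i<k$.

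Let $A=A(\mathbf P)$. Each $x\in P_k$ defines a homomorphism $C_k\to A$ by $e_i\mapsto\beta^{k-i}x$. This gives compatible injections $P_k\to\mathrm{Hom}(C_k,A)$.

Conversely, let $\psi\in\mathrm{Hom}(C_{k+1},A)$ and $x_i=\psi(e_i)$. By (5), $x_i\in\mathbb QP_i$ and $x_i=\beta x_{i+1}$. By the formula for $A_{(p)}$, an element of $A\cap\mathbb QP_i$ has denominators involving only $p_i$ and, if $i>0$, $q_{i-1}$. Applying this to both sides of $x_k=\beta x_{k+1}$ shows that $x_k\in P_k$. So the restriction of $\psi$ to $C_k$ comes from $P_k$. It follows that $\mathbf P\cong(\mathrm{Hom}(C_k,A))_k$. By Theorem B(1), the tower of $\mathrm{Ext}(C_*,A)$ is isomorphic to $(P_k/\mathrm{im}(\lim\mathbf P))_k$.

Given a reduced tower $\mathbf D$, choose countable free groups with surjections $P_0\to D_0$ and $P_{k+1}\to P_k\times_{D_k}D_{k+1}$. The kernels of $P_k\to D_k$ form a tower with surjective bonding maps. Its limit is $\lim\mathbf P$, since $\lim\mathbf D=0$. Hence $P_k/\mathrm{im}(\lim\mathbf P)=D_k$. ∎

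**Proof of Theorem C.** Choose a tight topology. If (1) fails, then by Corollary 4.2 some component $Y$ has a tower $\mathbf D$ that is not pro-zero. The relation $E|_Y$ is Borel, since it comes from a free action of a quotient of $N$. It does not reduce to $E_0$, again by Corollary 4.2. Realize $\mathbf D$ by Proposition 7.1. Theorem A gives $\mathrm{Ext}(C_*,A)\sim_BE|_Y$, and $\mathrm{Ph}^1\mathrm{Ext}(C_*,A)\cong\lim^1\mathbf D\neq0$. The two alternatives exclude each other by Corollary 4.2. ∎

**Proof of Theorem D(1).** Torsion-free groups of finite rank that map onto each other have equal rank, so the surjections are isomorphisms. Apply Theorem B(2). ∎

**Proof of Theorem D(2).** Theorem A and Corollary 4.2 give $E_0^\omega<_BE_B$. Suppose $E\in\mathcal A$, $E\le_BE_B$ and $E\not\le_BE_0^\omega$. Then $E$ is Borel, and one of its towers $\mathbf D$ is not pro-zero and embeds in the tower of $E_B$.

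The tower of $E_B$ is isomorphic to a tower of infinite cyclic groups. An embedding has pro-zero kernel, so $\mathbf D$ is also isomorphic to such a tower, and $\mathbf D^\vee$ has rank one. By Lemma 6.1, $B$ maps onto $\mathbf D^\vee$. Hence $B\cong\mathbf D^\vee$, the two towers are isomorphic, and $E_B\le_BE$ by Theorem A. ∎

For the last part, let $T$ be a nonempty tree on $2\times\omega$, and put $T(s)=\{u:(u,s)\in T\}$. Write $S\le_{\max}T$ if there is a map $f:\omega^{<\omega}\to\omega^{<\omega}$, preserving length and extension, with $S(s)\subseteq T(f(s))$ for all $s$. Louveau and Rosendal [LR] proved that every analytic quasi-order Borel reduces to $\le_{\max}$.

**Proposition 7.2.** *There is a Borel assignment $T\mapsto B_T$ of nonzero, countable, $2$-divisible torsion-free abelian groups such that $S\le_{\max}T$ if and only if $B_T$ is a quotient of $B_S$.*

*Proof.* Let $L$ be free on $\{e_s:s\in\omega^{<\omega}\}$, and let $\epsilon:\mathbb QL\to\mathbb Q$ be the sum of the coefficients. Choose distinct primes $p_n,q_n,r_u>3$, for $n\in\omega$ and $u\in2^{<\omega}$. Define $A_T$ by (4), with
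$$L_2=L,\qquad L_3=L\cap\ker\epsilon,\qquad L_{p_n}=\langle e_s:|s|=n\rangle,$$
$$L_{q_n}=\langle e_s-e_{s|n}:|s|=n+1\rangle,\qquad L_{r_u}=\mathbb Ze_\emptyset+\langle e_s:u\in T(s)\rangle.$$
Put $M=\mathbb Z[1/6]^{(\omega)}$ and $B_T=A_T\oplus M$. This group is $2$-divisible by (5).

Suppose $f$ witnesses $S\le_{\max}T$. Then $e_s\mapsto e_{f(s)}$ defines a homomorphism $g:A_S\to A_T$ with $\epsilon g=\epsilon$. The groups $\epsilon(L_p)$ do not depend on the tree, so $\epsilon(A_S)=\epsilon(A_T)$. Hence
$$A_T=g(A_S)+(A_T\cap\ker\epsilon).$$
By (5), $A_T\cap\ker\epsilon$ is a countable $\mathbb Z[1/6]$-module. So $M$ maps onto $(A_T\cap\ker\epsilon)\oplus M$. Together with $g$, this gives a surjection $B_S\to B_T$.

Conversely, let $g:B_S\to B_T$ be a surjective homomorphism. Localizing at $3$ shows that $B_S/3B_S$ and $B_T/3B_T$ have order $3$ and are generated by $e_\emptyset$. So $g(e_\emptyset)\ne0$. By (5):

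* $g(e_s)$ is supported on sequences of length $|s|$;
* if $|s|=n+1$, then $g(e_{s|n})$ is the image of $g(e_s)$ under $e_t\mapsto e_{t|n}$;
* if $s\ne\emptyset$ and $u\in S(s)$, then $u\in T(t)$ for every $t$ in the support of $g(e_s)$.

The first two properties let us recursively choose $f(s)$ in the support of $g(e_s)$ so that $f$ preserves length and extension. The third gives $S(s)\subseteq T(f(s))$ for $s\neq\emptyset$. For $s=\emptyset$ this inclusion holds because $T$ is nonempty. ∎

**Proof of Theorem D(3).** Every $2$-divisible group is coreduced. The kernel of a homomorphism $B_S\to B_T$ is pure in $B_S$, hence $2$-divisible. So Theorem B(2) and Proposition 7.2 give
$$S\le_{\max}T\iff E_{B_T}\le_BE_{B_S}.$$
Take a Borel reduction $z\mapsto T_z$ of the reverse of $\preceq$ to $\le_{\max}$, and put $C_z=C_{B_{T_z}}$. The constructions of $B_T$ and $C_B$ are explicit, so this assignment is Borel. ∎

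## References

[A] S. Allison, *Non-Archimedean TSI Polish groups and their potential Borel complexity spectrum*, arXiv:2010.05085.

[AS] S. Allison and A. Shani, *Actions of tame abelian product groups*, arXiv:2105.05144.

[BK] H. Becker and A. S. Kechris, *The Descriptive Set Theory of Polish Group Actions*, Cambridge University Press, 1996.

[BLP] J. Bergfalk, M. Lupini and A. Panagiotopoulos, *The definable content of homological invariants I: Ext & lim¹*, arXiv:2008.08782.

[CL] M. Casarosa and M. Lupini, *Projective length, phantom extensions, and the structure of flat modules*, arXiv:2506.17982.

[DG] L. Ding and S. Gao, *Non-archimedean abelian Polish groups and their actions*, arXiv:1512.07677.

[DJK] R. Dougherty, S. Jackson and A. S. Kechris, *The structure of hyperfinite Borel equivalence relations*, Trans. Amer. Math. Soc. 341 (1994).

[G] B. Gray, *Spaces of the same n-type, for all n*, Topology 5 (1966).

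[GJ] S. Gao and S. Jackson, *Countable abelian group actions and hyperfinite equivalence relations*, Invent. Math. 201 (2015).

[GLNP] S. Gao, F. Li, A. Nies and G. Paolini, *The epimorphism relation among countable groups is a complete analytic quasi-order*, arXiv:2511.06517.

[HK] G. Hjorth and A. S. Kechris, *Recent developments in the theory of Borel reducibility*, Fund. Math. 170 (2001).

[K] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[L] M. Lupini, *Projective length, phantom extensions, and the structure of torsion modules*, arXiv:2102.03477.

[LR] A. Louveau and C. Rosendal, *Complete analytic equivalence relations*, Trans. Amer. Math. Soc. 357 (2005).

[S1] S. Solecki, *Equivalence relations induced by actions of Polish groups*, Trans. Amer. Math. Soc. 347 (1995).

[S2] S. Solecki, *Polish group topologies*, in *Sets and Proofs*, Cambridge University Press, 1999.
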